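\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\CX}{\mathcal X}
\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\sK}{\mathsf K}
\newcommand{\cS}{\check\Sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Torsion D-Brane Charges in All Phases:\\
Mirror Symmetry over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mirror symmetry is expected to identify the D-brane charge groups of mirror
compactifications, torsion included. We prove this for toric mirror pairs,
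in every dimension and every phase. In particular,
$K^i(Z)\simeq K^{i+n}(\check Z)$ for all Batyrev--Borisov pairs of
Calabi--Yau $n$-folds, and the analogous statement holds for all
Berglund--H\"ubsch--Krawitz pairs and their nonabelian permutation
orbifolds. The proof turns the superpotential into an $H$-flux and mirror
symmetry into T-duality of smooth torus bundles. We obtain a local system of
integral charge groups on the whole toric K\"ahler moduli space, which
reduces to the charge group of each phase in the corresponding limit. As an
example, we settle two questions left open by Brunner and Distler about the
monodromies of the $\BZ_5\times\BZ_5$ quotient of the quintic.
\end{abstract}

\section{Introduction}\label{sec:intro}

The charge of a D-brane on a large Calabi--Yau manifold is a class in
K-theory \cite{MM,Witten}. Some of these classes are torsion, and periods
cannot detect them. Brunner and Distler \cite{BD} asked for a ``quantum
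K-theory'' that keeps track of all charges throughout the K\"ahler moduli
space and agrees with topological K-theory at large radius. They did not
define such a theory. For two free quotients of the quintic, they inferred
its monodromies from consistency conditions and from boundary states at the
Gepner point. For the second quotient they could not prove that the torsion
is fixed, and the conifold monodromies remained ambiguous. Further examples
appeared in \cite{BDM}.

The local picture has since become clear. The charge group of a
Landau--Ginzburg or hybrid phase is the topological K-theory of its category
of matrix factorizations \cite{BrDy,HLP}, and neighbouring phases have
equivalent categories \cite{Orlov,HHP,BFK}. Actions of the fundamental group
of the entire moduli space are known for special classes of models, such as
quasi-symmetric ones \cite{HLS} and toric Calabi--Yau varieties without
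superpotential \cite{SV}.

The obvious candidate for a global definition is the K-theory of the mirror
family. For threefolds, this requires
\begin{equation}\label{eq:conj}
K^0(Z)\simeq K^1(\check Z),\qquad K^1(Z)\simeq K^0(\check Z)
\end{equation}
over the integers. The ranks agree by the mirror symmetry of Hodge numbers,
which is known for complete intersections \cite{BBhodge}, for
Landau--Ginzburg orbifolds \cite{Krawitz}, and for Clarke's common
generalization of the two \cite{Clarke,HL}. For Gepner models, K-theory with
complex coefficients was computed in \cite{BSN}. Much less is known about
the torsion. Batyrev and Kreuzer \cite{BK} compared it for hypersurfaces in
toric fourfolds by going through the list of reflexive polytopes. Treumann
\cite{Treumann} proved \eqref{eq:conj} for a pair of flat threefolds and
recorded the general case as open, and \cite{CMM} takes it as a physical
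input. Homological mirror symmetry, where it is known \cite{GHHPS}, would
give \eqref{eq:conj} only together with a conjectural description of the
topological K-theory of Fukaya categories \cite[\S3]{Treumann}.

Here we prove the integral statement for mirror pairs of abelian linear
$\sigma$-models, in any dimension, with either model in any phase. We also
allow a further orbifold by a finite group of permutations. The K-theory of
the mirror family is then a quantum K-theory of the kind sought in
\cite{BD}. It reproduces the charge group in each phase, and its monodromies
there are tensor products with line bundles.

The strategy, as in \cite{Treumann}, is to use a Poincar\'e line bundle on
dual torus fibrations. The difficulty with that strategy lies in the
singular fibres. We avoid them by using a base which contains the
homogeneous coordinates of \emph{both} models, and working equivariantly.
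Over this base the two torus bundles are smooth, and each superpotential
becomes an $H$-flux. The doubled set of fields recalls the parent theory of
Morrison and Plesser \cite{MP}, and the base is stratified by the orthogonal
pairs of cones that occur in \cite{Borisov,HL}.

Our results concern groups of charges and their monodromies. We do not
construct boundary states or decide which charges are carried by stable
branes. Nor do we compare our isomorphism with central charges, with the
bilinear pairings, or with the equivalences of \cite{HHP}.

In \S\ref{sec:models} we describe the models and state the result. The proof
occupies \S\ref{sec:local}, where we replace the superpotential by its
individual monomials, and \S\ref{sec:T}, where we T-dualize. We apply it to
the standard mirror constructions in \S\ref{sec:pairs} and return to the
example of \cite{BD} in \S\ref{sec:quintic}.

\section{K-theory and Toric Models}\label{sec:models}

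\subsection{The models}

Let $N$ and $M$ be dual lattices of rank $d$. We write $T_N=N_\BR/N$,
$T_M=M_\BR/M$, $T^I=\BR^I/\BZ^I$ and $e(x)=e^{2\pi ix}$. Following
\cite{Clarke}, a mirror pair is specified by nonempty finite sets
$\{b_i\}_{i\in I}\subset N$ and $\{a_j\}_{j\in J}\subset M$ with
\begin{equation}
n_{ij}=\pr{a_j}{b_i}\geq0 .
\end{equation}
We assume that each set lies on an affine hyperplane which misses the
origin. For the $b_i$ this says that the gauge charges sum to zero. For the
$a_j$ it says that the superpotential is quasi-homogeneous.

We also fix a finite group $S$, possibly trivial, which acts on $N$ and
preserves both sets. All triangulations, coefficients, heights and norms
below are taken to be $S$-invariant.

A \emph{phase} is a regular triangulation $\Sigma$ of the convex hull of the
$b_i$, with vertices among the $b_i$. We view it as a collection of subsets
of $I$, including $\emptyset$. ``Regular'' means that one can assign heights
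to the $b_i$ with the following property: among the convex combinations of
the $b_i$ representing a given point, the one supported on a simplex of
$\Sigma$ is the unique one of least average height. By the hyperplane
condition, the vertices of a simplex are linearly independent.

For $z\in\BC^I$ let $\sigma(z)=\{i:z_i=0\}$, and put
\begin{equation}
\tX=\{(z,x)\in\BC^I\times(N\otimes\BC^*):\ \sigma(z)\in\Sigma\},\qquad
\CX_\Sigma=[\tX/(\BC^*)^I].
\end{equation}
The $i$-th factor of $(\BC^*)^I$ acts on $z_i$ with weight one and on $x$
through the cocharacter $-b_i$. This is the homogeneous-coordinate
description of a toric orbifold, with divisors $D_i=\{z_i=0\}$. The
superpotential is the invariant function
\begin{equation}
W_c=\sum_j m_j,\qquad m_j=c_j\,x^{a_j}\prod_i z_i^{n_{ij}},\qquad
c\in(\BC^*)^J .
\end{equation}
We call $c$ \emph{nondegenerate} if, for some $\kappa>0$,
\begin{equation}\label{eq:nondeg}
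\Bigl|\sum_j m_ja_j\Bigr|\geq\kappa\sum_j|m_j|\qquad\text{on }\tX .
\end{equation}
It suffices to check this where all $z_i\neq0$, so the condition does not
involve $\Sigma$. By compactness, it says that $\sum m_ja_j$ has no zero on
the projective toric variety defined by the $a_j$. This is the usual
condition that $c$ avoid the discriminant \cite[Ch.~10]{GKZ}. It defines a
Zariski-open, hence connected, set of coefficients.

The mirror is obtained by exchanging $(N,b_i)$ with $(M,a_j)$. Its phase is
a regular triangulation $\cS$ of the convex hull of the $a_j$. We call its
homogeneous coordinates $w\in\BC^J$, with $\tau(w)=\{j:w_j=0\}$, and its
superpotential $\check W_{\check c}$. Up to rescalings of the mirror
variables, the coefficients $\check c\in(\BC^*)^I$ are the toric K\"ahler
parameters of the original model.

Fix heights $h_j$ for $\cS$. We say that $c$ lies in the \emph{corner} of
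$\cS$ if
\begin{equation}\label{eq:corner}
c_j=e^{-th_j}\,e(\gamma_j),\qquad \gamma\in\BR^J,\quad t\geq t_0 ,
\end{equation}
where $t_0$ is a constant fixed in \S\ref{sec:corner}. In the same way,
$\check c$ may lie in the corner of $\Sigma$, with angles
$\check\gamma\in\BR^I$. This is the region of the K\"ahler moduli space deep
inside the phase $\Sigma$.

\subsection{D-brane charge}\label{sec:charge}

All K-groups will be $\BZ_2$-graded and compactly supported. For a real
representation $V$ of $S$, define
\begin{equation}\label{eq:charge}
\sK^\bullet(\Sigma,W;V)=
K^\bullet_{T^I\rtimes S}\bigl((\{\re W\leq0\}/\BR^I_{>0})\times V\bigr).
\end{equation}
For $V=0$ we drop $V$ from the notation. The result is the orbifold K-theory
of the locus $\re W\leq0$ in $[\CX_\Sigma/S]$, and we take it as the charge
group of the phase.

The factor $V$ is a generalized shift of degree. By the Thom isomorphism, a
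summand $V\oplus V\simeq V\otimes\BC$ can always be removed. If $V$ has an
equivariant spin$^c$ structure, for instance if $|S|$ is odd, it simply
shifts the degree by $\dim V$. Two cases show that \eqref{eq:charge} is the
familiar charge group.

\paragraph{Geometrical phases:}
Suppose that $\CX_\Sigma$ is a vector bundle over a compact orbifold and
that $W=\sum p_kG_k$ is linear in the fibre coordinates $p_k$. Let
$Z=\{G_k=0\}$. Over the complement of $Z$, the locus $\re W\leq0$ is a
bundle of closed half-spaces. It has a factor $[0,\infty)$, so its K-theory
vanishes. Over $Z$ it is the whole complex vector bundle. Hence
\begin{equation}\label{eq:geom}
\sK^\bullet(\Sigma,W)=K^\bullet([Z/S]).
\end{equation}

\paragraph{Landau--Ginzburg phases:}
Suppose that $\CX_\Sigma=[\BC^d/G]$ and that $W$ has positive weights and an
isolated critical point. Then $\{\re W\leq0\}$ is the cone over a manifold
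with boundary in $S^{2d-1}$, which has the equivariant homotopy type of the
Milnor fibre $F$. Hence
\begin{equation}\label{eq:LG}
\sK^\bullet(\Sigma,W)=K^\bullet_{G\rtimes S}(\BC^d,F).
\end{equation}
This is the group that arises from matrix factorizations in \cite{BrDy}.

\subsection{Mirror symmetry and monodromies}

\begin{theorem}
Let $\Sigma$ and $\cS$ be any two phases of a mirror pair.
\begin{enumerate}
\item[(a)] The groups $\sK^\bullet(\Sigma,W_c;V)$ form a local system on the
set of nondegenerate $c$. This set contains every corner. The same holds
for the mirror.
\item[(b)] Let $c$ lie in the corner of $\cS$ and $\check c$ in the corner
of $\Sigma$, with angles $\gamma$ and $\check\gamma$. There is an
isomorphism
\begin{equation}\label{eq:main}
\Phi:\ \sK^\bullet(\Sigma,W_c)\ \xrightarrow{\ \sim\ }\
\sK^\bullet(\cS,\check W_{\check c};N_\BR).
\end{equation}
It commutes with any given finite group of lattice automorphisms that
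normalizes $S$ and preserves all the data. If $N_\BR$ is equivariantly
spin$^c$, the right side is $\sK^{\bullet+d}(\cS,\check W_{\check c})$.
\item[(c)] For invariant $k\in\BZ^I$, $\Phi$ identifies the monodromy along
the loop $\check\gamma+sk$, $0\leq s\leq1$, with
$v\mapsto v\otimes\CO(-\sum k_iD_i)$.
\end{enumerate}
\end{theorem}

By (a) and connectedness, the two sides of \eqref{eq:main} are isomorphic
for all nondegenerate $c$ and $\check c$.

Now hold $\cS$ and $c$ fixed and vary $\Sigma$. The local system
\begin{equation}\label{eq:Q}
\CQ^\bullet(\check c)=\sK^\bullet(\cS,\check W_{\check c};N_\BR)
\end{equation}
is defined at every nonsingular value of the toric K\"ahler parameters, and
it does not involve $\Sigma$. By (b), its fibre deep inside \emph{any} phase
is the charge group of that phase, whether geometrical, Landau--Ginzburg or
hybrid. By (c), its monodromies there are the expected ones: shifts of the
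$B$-field at large radius, and quantum symmetries at a Gepner point. This is
our quantum K-theory.

\subsection{Some tools}\label{sec:tools}

Call a space \emph{acyclic} if its product with every $V$ has vanishing
equivariant K-theory. Call an inclusion $U\subset U'$ of invariant open sets
an \emph{equivalence} if $U'\setminus U$ is acyclic. By the long exact
sequence, this is the same as asking that extension by zero from $U$ to $U'$
be an isomorphism for every $V$. It is also the same as asking this of
restriction from the complement of $U$ to the complement of $U'$. We will
use four standard facts.

\begin{enumerate}
\item[(K1)] \emph{Strata.} A map that respects a finite stratification is an
isomorphism on K-theory if it is one on each stratum. This is the five
lemma. If the group permutes the strata, one uses the stabilizer of each.

\item[(K2)] \emph{Homotopy.} Let $U\subset U'$ be open in a manifold whose
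tangent bundle is equivariantly a product with a fixed representation. If
the inclusion is an equivariant homotopy equivalence, it is an equivalence.
Indeed, the trivialization K-orients all equivariant maps between such sets.
The push-forward is functorial and homotopy invariant, and for an open
inclusion it is extension by zero \cite{EM}. We apply this only to abelian
Lie groups with affine group actions.

\item[(K3)] \emph{Interleaving.} If $U_1\subset U_2\subset U_3\subset U_4$,
and $U_1\subset U_3$ and $U_2\subset U_4$ are equivalences, then so is
$U_2\subset U_3$. The middle map is surjective by the first hypothesis and
injective by the second.

\item[(K4)] \emph{Parameters.} A space over $[0,1]$ with acyclic fibres is
acyclic. By Mayer--Vietoris, a nonzero class stays nonzero over one half of
the interval. Repeating this and using the continuity of K-theory, we would
find a nonzero class on a fibre.
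\end{enumerate}

\section{Localizing the Superpotential}\label{sec:local}

The group $\BR^I_{>0}$ acts freely and properly on $\tX$. The resulting
principal bundle has an equivariant section, by averaging. So we may work on
$\tX$ itself, at the cost of adding $\BR^I$ to $V$. In this section
everything is equivariant for $T^I\rtimes S$.

Let $\nu=\sum|m_j|$ and $C=\max|a_j|$. On the open set $\nu>0$, put
\begin{equation}
\lambda_j=\frac{|m_j|}{\nu},\qquad \mu=\sum_j\lambda_ja_j,\qquad
f=\frac{\re W}{\nu},\qquad A_\epsilon=\{f>\epsilon\}.
\end{equation}
Where $m_j\neq0$, put $\zeta_j=m_j/|m_j|$. The locus $\re W\leq0$ is
$\tX\setminus A_0$.

We stratify $\tX$ by $\sigma=\sigma(z)$. On a stratum, the nonzero monomials
are those with $j\in J_\sigma=\{j:n_{ij}=0\text{ for all }i\in\sigma\}$.
Since $n_{ij}\geq0$, these $a_j$ are the ones lying on a certain face
$\Delta_\sigma$ of their convex hull. After absorbing the nonzero $z_i$ into
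$x$, the stratum becomes
\begin{equation}\label{eq:stratum}
(\BC^*)^{I\setminus\sigma}\times(N_\BC/2\pi iN),\qquad
m_j=c_je^{\pr{a_j}{\xi}}\quad(j\in J_\sigma),
\end{equation}
where $\xi$ is the coordinate on the second factor. Strata with
$J_\sigma=\emptyset$ do not meet $\{\nu>0\}$.

\subsection{Varying the coefficients}\label{sec:vary}

Suppose that \eqref{eq:nondeg} holds. We claim that
\begin{equation}\label{eq:flow}
A_\epsilon\subset A_0\ \text{ is an equivalence for }\
0\leq\epsilon\leq\kappa/2C .
\end{equation}
On the stratum \eqref{eq:stratum},
\[
df=\nu^{-1}\re\Bigl\langle\sum m_ja_j,\,d\xi\Bigr\rangle
-f\,\pr{\mu}{\re d\xi}.
\]
So $|df|\leq2C$ everywhere, and $|df|\geq\kappa/2$ where
$0\leq f\leq\kappa/2C$. The upward gradient flow in $\xi$ is therefore
complete. It preserves $A_0$ and $A_\epsilon$, and carries the first into
the second in a bounded time. Now (K2) and (K1) give \eqref{eq:flow}.

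If $c'$ is close to $c$, each $m_j$ changes by a constant factor close to
one. So \eqref{eq:nondeg} holds near $c$ with a common $\kappa$. Choose
$0<\delta\leq\kappa/6C$. On a neighbourhood of $c$ we have
$|f_{c'}-f_c|<\delta$ uniformly, and hence
\[
A_{3\delta}(c)\subset A_{2\delta}(c')\subset A_\delta(c)\subset A_0(c').
\]
By \eqref{eq:flow} and (K3), the middle inclusion is an equivalence, and
therefore so is the last. Restriction from the fixed space
$\tX\setminus A_\delta(c)$ thus trivializes the charge groups near $c$.

By (K4), the constant sections of this trivialization along a path are
exactly the restrictions of classes on the total space over the path. This
description makes no reference to $c$ or $\delta$, so the trivializations
fit together into a local system.

\subsection{The corner}\label{sec:corner}

For the rest of the proof, $c$ has the form \eqref{eq:corner}. Only the
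monomials of a single simplex can then be large at once. This is the idea
behind the tropical localization of Mikhalkin and Abouzaid
\cite{Mikhalkin,Abouzaid}. We need a simple version of it, valid on all
strata.

Let $\bar\lambda_j$ be the barycentric coordinates of $\mu$ in the
triangulation $\cS$. They are continuous on $\{\nu>0\}$. On the stratum
$\sigma$ we have $\mu\in\Delta_\sigma$, so $\bar\lambda_j>0$ implies
$m_j\neq0$.

Suppose $\tau\subset J$ is not a simplex of $\cS$. Write the average of the
$a_j$, $j\in\tau$, in barycentric coordinates as $\sum\beta_ka_k$. By
regularity, $g_\tau=|\tau|^{-1}\sum_\tau h_j-\sum\beta_kh_k$ is positive,
and
\[
\prod_{j\in\tau}\lambda_j^{1/|\tau|}
=e^{-tg_\tau}\prod_k\lambda_k^{\beta_k}\leq e^{-tg_\tau}.
\]
If $g>0$ is a lower bound for the $g_\tau$, the set
$\{j:\lambda_j>e^{-tg}\}$ must therefore be a simplex. The map
$\lambda\mapsto\bar\lambda$ is uniformly continuous and fixes the vectors
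supported on simplices. It follows that
$\sum|\lambda_j-\bar\lambda_j|\to0$ uniformly as $t\to\infty$.

Let $\kappa_0$ be the minimum of $|\sum y_ja_j|$ over complex vectors $y$
with $\sum|y_j|=1$ which are supported on a simplex. It is positive, by
linear independence. Put $\delta=\kappa_0/12C$, and choose $t_0$ so that
\begin{equation}\label{eq:close}
\sum_j|\lambda_j-\bar\lambda_j|<\delta\qquad\text{for }t\geq t_0 .
\end{equation}
Then $|\sum\lambda_j\zeta_ja_j|\geq\kappa_0-C\delta$, so \eqref{eq:nondeg}
holds with $\kappa=\kappa_0/2$. This completes the proof of (a). Note that
\eqref{eq:flow} now applies for $\epsilon\leq3\delta<1$.

\subsection{One monomial at a time}\label{sec:mono}

For $0\leq\epsilon<1$, define open subsets of $\{\nu>0\}$ by
\[
\bar A_\epsilon=\Bigl\{\sum\bar\lambda_j\re\zeta_j>\epsilon\Bigr\},\qquad
U_{j,\epsilon}=\{\bar\lambda_j>0,\ \re\zeta_j>\epsilon\},\qquad
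U_\epsilon=\bigcup_jU_{j,\epsilon}.
\]
For $r\in[0,\infty)^J$ write $\tau(r)=\{j:r_j=0\}$. Define open subsets of
$\tX\times[0,\infty)^J$ by
\begin{align*}
\CY_\epsilon&=\{(z,x,r):\ (z,x)\in U_{j,\epsilon}
\text{ for all }j\in\tau(r)\},\\
\CY&=\{(z,x,r):\ \tau(r)\in\cS,\ \ \re m_j>0\text{ for all }j\in\tau(r)\}.
\end{align*}
Our aim is an isomorphism, valid after taking the product with any $V$,
\begin{equation}\label{eq:loc}
K^\bullet_{T^I\rtimes S}\bigl((\tX\setminus A_0)\times\BR^J_{>0}\bigr)
\simeq K^\bullet_{T^I\rtimes S}(\CY).
\end{equation}

We first choose better coordinates on \eqref{eq:stratum}. The map
$\re\xi\mapsto\mu$ is the toric moment map. After dividing by the directions
annihilated by all $a_j-a_k$ with $j,k\in J_\sigma$, it is a diffeomorphism
onto the relative interior $\Delta_\sigma^\circ$ \cite[\S4.2]{Fulton}. So the
stratum is equivariantly the product of $\Delta_\sigma^\circ\times T_N$ with
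factors that play no role. The $\bar\lambda_j$ are functions on
$\Delta^\circ_\sigma$ and the $\zeta_j$ are functions on $T_N$.

In constructing homotopies we may use the closed face. For if $O$ is an
invariant open subset of $\Delta_\sigma\times T_N$, then
$O\cap(\Delta^\circ_\sigma\times T_N)\subset O$ is an equivariant homotopy
equivalence. To see this, move each point a small positive fraction of the
way to the barycentre of $\Delta_\sigma$, choosing the fraction continuously
so that the point travels less than its distance from the complement of $O$.

\paragraph{The inclusion $\bar A_\epsilon\subset U_\epsilon$ is an
equivalence:}
Put $y_j=\re\zeta_j-\epsilon$ and $y_j^+=\max(y_j,0)$. For $0\leq s\leq1$,
multiply each $\bar\lambda_j$ by $1-s+sy_j^+$, and rescale so that the sum
is one. On $U_\epsilon$ the sum does not vanish, so this defines a homotopy,
which moves $\mu$ within its closed simplex and preserves $U_\epsilon$. Up
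to a positive factor, it replaces $\sum\bar\lambda_jy_j$ by
\[
(1-s)\sum\bar\lambda_jy_j+s\sum\bar\lambda_j(y_j^+)^2 .
\]
So it preserves $\bar A_\epsilon$, and at $s=1$ it maps $U_\epsilon$ into
$\bar A_\epsilon$. Apply (K2) and (K1).

\paragraph{The inclusion $\CY_\epsilon\subset\CY$ is an equivalence:}
Stratify by $\sigma$ and $\tau=\tau(r)$. The two sets agree if
$\tau=\emptyset$. Both are empty unless $\tau\in\cS$ and
$\tau\subset J_\sigma$. In the remaining cases we must compare
\[
\{\bar\lambda_j>0\}_{j\in\tau}\times\{\re\zeta_j>\epsilon\}_{j\in\tau}
\ \subset\ \Delta_\sigma\times\{\re\zeta_j>0\}_{j\in\tau}.
\]
On each side the first factor is star-shaped about the barycentre of $\tau$.
For the second factor, the map $(a_j)_{j\in\tau}:N_\BR\to\BR^\tau$ is onto,
so it has a linear right inverse which commutes with the stabilizer of
$\tau$. Sliding along this right inverse contracts both second factors onto
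$\{\zeta_j=1\}_{j\in\tau}$. Again (K2) and (K1) apply.

\paragraph{The part of $\CY_\epsilon$ over $U_\epsilon$ is acyclic:}
Stratify $U_\epsilon$ by the nonempty set $\tau$ of those $j$ for which a
point lies in $U_{j,\epsilon}$. Over such a stratum, $\CY_\epsilon$ is a
product with $[0,\infty)^\tau\times\BR_{>0}^{J\setminus\tau}$. The map
$r\mapsto(\min r_j,\ r\bmod\BR(1,\dots,1))$ equivariantly identifies
$[0,\infty)^\tau$ with $[0,\infty)\times\BR^\tau/\BR$. Any product with
$[0,\infty)$ is acyclic.

\medskip
The rest of $\CY_\epsilon$ is $(\tX\setminus U_\epsilon)\times\BR^J_{>0}$.
The last two paragraphs therefore give isomorphisms
\begin{equation}\label{eq:zigzag}
K^\bullet\bigl((\tX\setminus U_\epsilon)\times\BR^J_{>0}\bigr)
\xleftarrow{\ \sim\ }K^\bullet(\CY_\epsilon)
\xrightarrow{\ \sim\ }K^\bullet(\CY).
\end{equation}
These commute with the maps that decrease $\epsilon$, and $\CY$ does not
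depend on $\epsilon$. Hence $U_{3\delta}\subset U_\delta$ is an equivalence,
and so is $\bar A_{3\delta}\subset\bar A_\delta$. By \eqref{eq:close},
\[
\bar A_{3\delta}\subset A_{2\delta}\subset\bar A_\delta\subset A_0 .
\]
Using \eqref{eq:flow} and (K3), we find that $\bar A_\delta\subset A_0$ is
an equivalence. The equivalences $A_0\supset\bar A_\delta\subset U_\delta$,
followed by \eqref{eq:zigzag}, give \eqref{eq:loc}.

\section{T-Duality}\label{sec:T}

\subsection{A common base}

Consider the open set
\begin{equation}
\Omega=\{(z,w)\in\BC^I\times\BC^J:\ \sigma(z)\in\Sigma,\ \tau(w)\in\cS,\
n_{ij}=0\text{ for }i\in\sigma(z),\,j\in\tau(w)\},
\end{equation}
and the two torus bundles $E=\Omega\times T_N$ and
$\check E=\Omega\times T_M$, with fibre coordinates $\theta$ and $\eta$. The
group $\Gamma=(T^I\times T^J)\rtimes S$ acts on both. An element $(t,t')$ of
its torus acts by
\[
z_i\mapsto e(t_i)z_i,\qquad w_j\mapsto e(t'_j)w_j,\qquad
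\theta\mapsto\theta-\sum t_ib_i,\qquad \eta\mapsto\eta-\sum t'_ja_j .
\]
Call a point \emph{generic} if all $z_i$ and $w_j$ are nonzero. There we
write $z_i=|z_i|e(\phi_i)$ and $w_j=|w_j|e(\psi_j)$, and form the
torus-invariant angles
\[
\Theta=\theta+\sum\phi_ib_i\in T_N,\qquad H=\eta+\sum\psi_ja_j\in T_M .
\]
The function $\pr{a_j}{\Theta}\in\BR/\BZ$ involves $\phi_i$ only if
$n_{ij}>0$. By the definition of $\Omega$, it extends smoothly to a
neighbourhood of $\{w_j=0\}$. A \emph{branch} $\ell_j$ is a local real lift
of it. Likewise, $\pr{H}{b_i}$ has branches $\check\ell_i$ near
$\{z_i=0\}$.

Now let
\begin{equation}
E_\gamma=\{\cos2\pi(\pr{a_j}{\Theta}+\gamma_j)>0
\text{ whenever }w_j=0\}\subset E .
\end{equation}
This is an invariant open set. Setting $x=\exp(u+2\pi i\theta)$ and
$r_j=|w_j|$, we see that
\begin{equation}\label{eq:YE}
\CY=(E_\gamma/T^J)\times N_\BR .
\end{equation}
The last condition in the definition of $\Omega$ holds on $\CY$ because
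$\re m_j>0$ forces $m_j\neq0$.

\subsection{The superpotential as an $H$-flux}\label{sec:flux}

We will build line bundles by the following device. Given a Hermitian line
bundle on the generic locus, we specify a unit section at the generic points
near each nongeneric point, and declare that it extends to a frame. This is
consistent if the ratios of these sections extend smoothly. The generic
locus is dense, so identities that hold there, such as cocycle conditions,
hold everywhere.

For $\alpha\in\{0,\frac12\}^J$, let $O_\alpha\subset E$ be the open set
where $\pr{a_j}{\Theta}\neq\alpha_j+\frac12$ whenever $w_j=0$. On it we use
the branches with $|\ell^\alpha_j-\alpha_j|<\frac12$. These charts cover
$E$, are torus-invariant, and are permuted by $S$. On
$O_\alpha\cap O_\beta$, let $L_{\beta\alpha}$ be the extension of the
trivial line bundle whose frame, near a point with $\tau(w)=\tau$, is
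\begin{equation}\label{eq:gerbe}
e\Bigl(-\sum_{j\in\tau}(\ell_j^\beta-\ell_j^\alpha)\psi_j\Bigr).
\end{equation}
The differences $\ell^\beta_j-\ell^\alpha_j$ are locally constant integers,
and they add on triple overlaps. So the $L_{\beta\alpha}$ define a
$\Gamma$-equivariant gerbe $\CG$ on $E$. A $\CG$-twisted bundle consists of
bundles $\mathcal V_\alpha$ with
$\mathcal V_\beta=L_{\beta\alpha}\otimes\mathcal V_\alpha$. We write
$K_\Gamma^{\CG}$ for the twisted K-theory, whose formal properties are
established in \cite{FHT1}. The same recipe, with $\check\ell_i$ and
$\phi_i$, gives a gerbe $\check\CG$ on $\check E$.

The set $E_\gamma$ can be added as one more chart, with the branches
$|\ell_j+\gamma_j|<\frac14$. This trivializes $\CG$ on $E_\gamma$. Pulling
back to $E_\gamma$ and extending by zero then defines
\begin{equation}\label{eq:Psi}
\Psi_\gamma:\ K^\bullet_{T^I\rtimes S}\bigl((E_\gamma/T^J)\times V\bigr)
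\longrightarrow K_\Gamma^{\CG,\bullet}(E\times V).
\end{equation}

We claim that $\Psi_\gamma$ is an isomorphism. By (K1), we may work on the
stratum $E_{\sigma\tau}$ where $\sigma(z)=\sigma$ and $\tau(w)=\tau$. There
$T^{J\setminus\tau}$ acts freely and can be divided out, while $T^\tau$ acts
trivially. Let $\widehat E\to E_{\sigma\tau}$ be the $\BZ^\tau$-cover given
by the choices of $(\ell_j)_{j\in\tau}$. A twisted bundle defines an
ordinary bundle on $\widehat E$. By \eqref{eq:gerbe}, the deck
transformation $k$ shifts its $T^\tau$-weights by $-k$. So the twisted
bundle is determined by its weight-zero part on $\widehat E$, and that part
is arbitrary. In K-theory, taking the weight-zero part is an isomorphism
\[
K^{\CG,\bullet}_{(T^I\times T^J)\rtimes S_{\sigma\tau}}(E_{\sigma\tau})
\simeq K^\bullet_{T^I\rtimes S_{\sigma\tau}}(\widehat E/T^J),
\]
where $S_{\sigma\tau}$ is the stabilizer. This is the decomposition of
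twisted K-theory under a normal subgroup that acts trivially
\cite[\S2]{FHT3}. Supports on $\widehat E$ are compact because a Fredholm
family is locally invertible on all but finitely many weight spaces.

Under this isomorphism, $\Psi_\gamma$ is extension by zero from the open set
$\{|\ell_j+\gamma_j|<\frac14\}_{j\in\tau}$. Slide $\theta$ along an
equivariant right inverse of $N_\BR\to\BR^\tau$. This contracts both the
open set and $\widehat E/T^J$ onto $\{\ell_j=-\gamma_j\}_{j\in\tau}$. By
(K2), the claim follows.

Combining \eqref{eq:loc}, \eqref{eq:YE} and \eqref{eq:Psi}, and doing the
same for the mirror, we have
\begin{equation}\label{eq:twisted}
\begin{split}
\sK^\bullet(\Sigma,W_c;V\oplus\BR^I\oplus\BR^J)
&\simeq K_\Gamma^{\CG,\bullet}(E\times N_\BR\times V),\\
\sK^\bullet(\cS,\check W_{\check c};V\oplus\BR^I\oplus\BR^J)
&\simeq K_\Gamma^{\check\CG,\bullet}(\check E\times M_\BR\times V).
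\end{split}
\end{equation}

\subsection{The Poincar\'e bundle}

The Poincar\'e line bundle on $T_N\times T_M$ has a unit section $\mathsf p$
over $N_\BR\times M_\BR$, and a connection, with
\begin{equation}\label{eq:poincare}
\mathsf p(\Theta+n,H+m)=e(\pr{H}{n})\,\mathsf p(\Theta,H),\qquad
\nabla\mathsf p=2\pi i\pr{dH}{\Theta}\,\mathsf p
\end{equation}
for $n\in N$ and $m\in M$. Pull it back by $(\Theta,H)$ to the generic locus
of $E\times_\Omega\check E$. The result, $\CP$, is $\Gamma$-equivariant. We
show that it extends to an isomorphism between the two gerbes.

Fix charts of $E$ and $\check E$, with branches $\ell$ and $\check\ell$, and
a point with $\sigma(z)=\sigma$ and $\tau(w)=\tau$. Near it, choose smooth
lifts $\theta'\in N_\BR$ of $\theta+\sum_{i\notin\sigma}\phi_ib_i$ and
$\eta'\in M_\BR$ of $\eta+\sum_{j\notin\tau}\psi_ja_j$. Because $n_{ij}=0$
on $\sigma\times\tau$, the quantities
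\[
k_j=\ell_j-\pr{a_j}{\theta'}\quad(j\in\tau),\qquad
\check\ell_i-\pr{\eta'}{b_i}\quad(i\in\sigma)
\]
are integers. We take as our frame
\begin{equation}\label{eq:frame}
\mathsf q=
e\Bigl(\sum_{j\in\tau}k_j\psi_j-\sum_{i\in\sigma}\check\ell_i\phi_i\Bigr)\;
\mathsf p\Bigl(\theta'+\sum_{i\in\sigma}\phi_ib_i,\
\eta'+\sum_{j\in\tau}\psi_ja_j\Bigr).
\end{equation}
There are five things to check. Each follows from \eqref{eq:poincare} and
the vanishing of $n_{ij}$ on $\sigma\times\tau$.
\begin{enumerate}
\item $\mathsf q$ is single-valued. Under $\phi_i\to\phi_i+1$ it is
multiplied by $e(\pr{\eta'}{b_i}-\check\ell_i)=1$. Under
$\psi_j\to\psi_j+1$ it is multiplied by $e(k_j)=1$.
\item The lifts do not matter. Changing $\eta'$ by $m\in M$ has no effect.
Changing $\theta'$ by $n\in N$ multiplies $\mathsf q$ by the smooth function
$e(\pr{\eta'}{n})$, since the terms in $\psi_j$ cancel.
\item The strata are compatible. At a nearby point with
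$\sigma'\subset\sigma$ and $\tau'\subset\tau$, absorb the newly defined
angles into $\theta'$ and $\eta'$. The ratio of the two frames is
$e(\sum_{\tau\setminus\tau'}k_j\psi_j
-\sum_{\sigma\setminus\sigma'}\check\ell_i\phi_i)$, which is smooth there.
\item The action of $\Gamma$ extends. The group $S$ permutes the frames, and
a small element $(t,t')$ of the torus changes $\mathsf q$ by the smooth
factor $e(\sum_\tau k_jt'_j-\sum_\sigma\check\ell_it_i)$.
\item The connection along $T_N\times T_M$ extends. At fixed $z$ and $w$,
the terms in $\phi_i$ cancel, leaving
\begin{equation}\label{eq:conn}
\nabla\mathsf q=2\pi i\pr{d\eta}{\theta'}\,\mathsf q .
\end{equation}
\end{enumerate}
So each pair of charts carries a line bundle $\CP_{\alpha\check\alpha}$
extending $\CP$. Comparing \eqref{eq:frame} with \eqref{eq:gerbe}, we read
off
\begin{equation}\label{eq:glue}
\CP_{\beta\check\alpha}=L_{\beta\alpha}^{-1}\otimes\CP_{\alpha\check\alpha},
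\qquad
\CP_{\alpha\check\beta}=
\check L_{\check\beta\check\alpha}\otimes\CP_{\alpha\check\alpha}.
\end{equation}
Thus tensoring with $\CP$ turns $\CG$-twisted classes into
$\check\CG$-twisted ones.

\subsection{The transform}

We are now in the setting of topological T-duality \cite{BEM}, in its
equivariant form \cite{DS}. Pull back to $E\times_\Omega\check E$, tensor
with $\CP$, and push forward along $T_N$, whose tangent space is $N_\BR$.
This defines
\begin{equation}\label{eq:T}
\mathsf T:\ K_\Gamma^{\CG,\bullet}(E\times N_\BR\times V)\longrightarrow
K_\Gamma^{\check\CG,\bullet}(\check E\times V).
\end{equation}
Using $\CP^{-1}$ and $T_M$, we get a transform $\mathsf T'$ in the opposite
direction. The proof that they are invertible is essentially Mukai's
\cite{Mukai}, and we give it for completeness.

By base change and the projection formula, $\mathsf T'\mathsf T$ is given by
a kernel on $E\times_\Omega E$. This kernel is the index of the family of
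Dirac operators on $T_M$ coupled to
$\CP(\theta_1,\cdot)\otimes\CP(\theta_2,\cdot)^{-1}$. (If $M_\BR$ is not
equivariantly spin$^c$, use the Clifford-linear Dirac operator.) The
branches $\check\ell_i$ cancel in $\mathsf q_1\otimes\mathsf q_2^{-1}$, so
this is a frame along all of $T_M$. By \eqref{eq:conn}, the connection in
this frame is the constant form $2\pi i\pr{d\eta}{\theta_1'-\theta_2'}$.

The Fourier modes are therefore labelled by the vectors $v\in N_\BR$ with
$v\equiv\theta_1-\theta_2$ modulo $N$. On the mode $v$, the Dirac operator
is Clifford multiplication by $2\pi v$. The family is invertible away from
the diagonal. Near the diagonal, only the mode with small $v$ contributes.
It gives the Thom class of the normal bundle, tensored with a line bundle
which is canonically trivial on the diagonal.

So, up to orientation conventions, the kernel is the class of the diagonal,
and $\mathsf T'\mathsf T$ is the Thom isomorphism that removes
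$N_\BR\oplus M_\BR\simeq N_\BC$. The same argument, with the tori exchanged,
applies to $\mathsf T\mathsf T'$. Hence $\mathsf T$ is an isomorphism.

Now take $V=\BR^I\oplus\BR^J$ in \eqref{eq:T} and in the first line of
\eqref{eq:twisted}. Take $V=\BR^I\oplus\BR^J\oplus N_\BR$ in the second
line. Removing doubled summands, we obtain \eqref{eq:main}. Every map used
is natural under symmetries of the data, once the norm is chosen invariant
under them. This proves (b).

\subsection{Monodromies}

Let $\check\gamma$ move along a path. The mirror version of \eqref{eq:loc}
is assembled from restrictions and extensions by zero with acyclic
complements. By (K4), these remain isomorphisms for the total spaces over
the path. The map $\check\Psi_{\check\gamma}$ is also defined on the total
space, and its target $(\check E,\check\CG)$ does not depend on
$\check\gamma$. So the second line of \eqref{eq:twisted} takes flat sections
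to constants.

Under $\check\gamma\to\check\gamma+k$, the set $\check E_{\check\gamma}$
returns to itself, but its branches change by $\check\ell\to\check\ell-k$.
By \eqref{eq:gerbe}, the two trivializations of $\check\CG$ differ by the
line bundle with global frame $e(\sum k_i\phi_i)$. This is the trivial
bundle on which $T^I$ acts by $\chi^{-k}$, where $\chi^k(t)=e(\sum k_it_i)$.
Therefore
\[
\check\Psi_{\check\gamma+k}=\chi^{k}\,\check\Psi_{\check\gamma},
\]
and the monodromy acts on $K^{\check\CG}_\Gamma$ as multiplication by
$\chi^{-k}$. Both $\mathsf T$ and the first line of \eqref{eq:twisted}
commute with multiplication by characters of $T^I\rtimes S$. On
$\CX_\Sigma$, the character $\chi^k$ is the line bundle
$\CO(\sum k_iD_i)$. This proves (c), and with it the theorem.

\section{The K-theory of Mirror Pairs}\label{sec:pairs}

\subsection{Complete intersections}

A nef partition of length $r$ of a $D$-dimensional reflexive polytope
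defines a pair of dual Gorenstein cones of dimension $d=D+r$ \cite{BBcones}.
Let the $b_i$ and $a_j$ be their lattice points of degree one. Choose
projective simplicial crepant partial resolutions of the two ambient toric
varieties. These give geometrical phases $\Sigma$ and $\cS$, whose complete
intersections $Z$ and $\check Z$ are the Batyrev--Borisov mirror pair. Their
dimension $n=D-r$ has the same parity as $d$. For generic defining
equations, the theorem and \eqref{eq:geom} give
\begin{equation}\label{eq:BB}
K^i(Z)\simeq K^{i+n}(\check Z).
\end{equation}
In general $Z$ and $\check Z$ are orbifolds, and this is orbifold K-theory.
For $n=3$ and maximal resolutions they are manifolds \cite{BBci}, so
\eqref{eq:conj} holds for all these threefolds, in any codimension.

For a Calabi--Yau threefold with $H^1=0$ there are exact sequences \cite{BD}
\begin{equation}\label{eq:AH}
0\to H^4_{tor}\to K^0_{tor}\to H^2_{tor}\to0,\qquad
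0\to H^5\to K^1_{tor}\to H^3_{tor}\to0 .
\end{equation}
So if $Z$ and $\check Z$ have finite fundamental groups, the product
$|H_1|\cdot|H^3_{tor}|$ is the same for both. If, moreover, $H^3(Z)$ is
torsion-free and $\check Z$ is simply connected, then
$H^3(\check Z)_{tor}\simeq\operatorname{Hom}(\pi_1(Z),U(1))$. This extends
to such complete intersections the exchange of fundamental and Brauer groups
found for hypersurfaces in \cite{BK}.

\subsection{Landau--Ginzburg orbifolds}

Let $W=\sum_j\prod_iz_i^{n_{ij}}$ be an invertible polynomial in $d$
variables, and $G$ any group of diagonal symmetries. Let $S$ be a group of
permutations of the variables which preserves $W$ and $G$. Take the $b_i$ to
be the standard basis of $\BZ^d$, the $a_j$ to be the exponent vectors, and
$N\supset\BZ^d$ to be the lattice with $N/\BZ^d=G$. Both sets are bases over
$\BR$, so the hyperplane and nondegeneracy conditions hold automatically.
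The mirror is the transposed polynomial $W^T$ with the dual group
$G^T=M/\sum\BZ a_j$ \cite{BH,Krawitz}. By \eqref{eq:LG},
\begin{equation}\label{eq:BHK}
K^\bullet_{G\rtimes S}(\BC^d,F)\simeq
K^\bullet_{G^T\rtimes S}\bigl((\BC^d,F^T)\times\BR^d\bigr),
\end{equation}
where $\BR^d$ is the permutation representation. For trivial $S$ the last
factor shifts the degree by $d$. This case includes all Greene--Plesser
pairs of Gepner orbifolds.

For nontrivial $S$, \eqref{eq:BHK} is an integral version of the nonabelian
duality suggested by Takahashi. Ebeling and Gusein-Zade \cite{EG1} found
that this duality, formulated without the factor $\BR^d$, needs a
\emph{parity condition}: $\dim(\BR^d)^{S'}\equiv d$ modulo $2$ for all
subgroups $S'\subset S$. For cyclic $S$ satisfying the condition, they
proved that the reduced orbifold Euler characteristics of $F$ and $F^T$
agree up to sign \cite{EG2}.

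Equation \eqref{eq:BHK} needs no such condition, and it accounts for theirs.
Over $\BC$, equivariant K-theory is a sum over conjugacy classes $[g]$ of
the centralizer-invariant cohomology of the fixed loci \cite{AS}. The factor
$\BR^d$ shifts the degree of the $g$-sector by $\dim(\BR^d)^g$. It also
multiplies the action of a centralizing element $h$ by
\[
\det\bigl(h|_{(\BR^d)^g}\bigr)
=(-1)^{\dim(\BR^d)^g-\dim(\BR^d)^{\langle g,h\rangle}} .
\]
Under the parity condition, every shift is $d$ modulo $2$ and every sign is
$+1$. So the even and odd state spaces of the two orbifolds have the same
dimensions, after a shift by $d$. Taking the difference extends the result
of \cite{EG2} to every $S$ satisfying the parity condition.

As a check, take $W=z_1^k+z_2^k$ with $G=1$ and $S=\BZ_2$, which violates
the condition. The left side of \eqref{eq:BHK} has even rank
$\binom{k-1}2$ and odd rank $k-1$. Without the factor $\BR^2$, the mirror
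has only even states: $\binom k2$ from the diagonal sectors and $k-1$ from
the sectors that exchange the variables. The factor $\BR^2$ removes the
$k-1$ diagonal sectors $(g,g)$ and makes the exchange sectors odd. The ranks
then agree.

\section{The $\BZ_5\times\BZ_5$ Quotient of the Quintic}\label{sec:quintic}

Let $Z$ be the quotient of a smooth quintic
$\sum z_k^5+c_*\prod z_k=0$, with $k\in\BZ_5$, by the free action
\[
z_k\mapsto e(k/5)\,z_k,\qquad z_k\mapsto z_{k+1}.
\]
This is the manifold called $W$ in \cite{BD}. Its groups $H^3$ and $H^4$ are
torsion-free \cite{AM}. As shown in \cite{BD}, $K^0(Z)$ is generated by the
torsion subgroup $\BZ_5\times\BZ_5$ and four free generators
\begin{equation}\label{eq:basis}
\CO,\qquad \CO(D)-\CO,\qquad \CO_C,\qquad \CO_p .
\end{equation}
Here $C$ is an elliptic curve generating $H_2(Z)$ and $p$ is a point. The
line bundle is specified in \cite{BD} only up to a flat one. We fix it by
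taking $D$ to be the image of $\{\prod z_k=0\}$.

The K\"ahler moduli space is a plane, with a conifold point at each fifth
root of unity. Brunner and Distler gave the monodromies on $K^0/K^0_{tor}$,
which we do not rederive. They left open whether the torsion is fixed. They
also noted that four of their conifold monodromies could be modified to
\begin{equation}\label{eq:ambig}
v\mapsto v-(v,u_l)(u_l+\vartheta),\qquad l=1,\dots,4,
\end{equation}
for any torsion class $\vartheta$. Here $(\cdot,\cdot)$ is the intersection
form, and the $u_l$ (their $w_l$) are integer combinations of
\eqref{eq:basis} with $(\CO_C,u_l)=5-l$. We answer both questions for the
local system \eqref{eq:Q}.

\subsection{The mirror family}

Take
\[
N=\BZ^5+\BZ\,\tfrac15(1,1,1,1,1)+\BZ\,\tfrac15(0,1,2,3,4),
\]
and let $S=\BZ_5$ permute the coordinates cyclically. The $b_i$ are the
standard basis vectors and $\frac15(1,1,1,1,1)$. The $a_j$ are five times
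the standard basis vectors and $(1,1,1,1,1)$. Each model has two phases: the
undivided simplex, and its subdivision at the centre. The first gives the
nonabelian Gepner orbifold of \cite{BD}, and the second gives $Z$.

We put the mirror in its geometrical phase. Since $|S|$ and $d=5$ are odd,
\begin{equation}
\CQ^i(\psi)=K^{i+1}_{\check G}(Y_\psi),\qquad
Y_\psi=\Bigl\{\sum w_k^5-5\psi\prod w_k=0\Bigr\}\subset\mathbb P^4,
\end{equation}
where $\check G=(M/\sum\BZ a_j)\rtimes S$ has order $125$, and $\psi$ now
denotes the K\"ahler coordinate. This is a local system for all
$\psi^5\neq1$, including $\psi=0$. By the theorem, it is $K^i(Z)$ at large
$\psi$ and the charge group of the Gepner orbifold at small $\psi$.

\subsection{Action on the torsion}

At each conifold point, $Y_\psi$ acquires nodes. By the equivariant Morse
lemma, the Milnor fibre of a node with stabilizer $G'$ is a disc bundle in
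$T^*S^3$, where $S^3$ is the unit sphere of a real representation of $G'$.
Let $B$ be the union of the Milnor fibres. The monodromy is induced by an
equivariant diffeomorphism $h$ which is the identity outside the interior of
$B$. So $h^*-1$ factors through the variation map:
\begin{equation}\label{eq:var}
K^i_{\check G}(Y_\psi)\to K^i_{\check G}(B)\to
K^i_{\check G}(B,\partial B)\to K^i_{\check G}(Y_\psi).
\end{equation}

Since $|G'|$ is odd, its representation $\BR^4$ admits an invariant complex
structure. The Gysin sequence then embeds $K^1_{G'}(S^3)$ in the
representation ring of $G'$, so it is torsion-free. The group
$K^1_{\check G}(B)$ is a sum of such groups. So is
$K^0_{\check G}(B,\partial B)$, by the Thom isomorphism. For either value of
$i$, \eqref{eq:var} thus passes through a torsion-free group.

The five conifold loops generate the fundamental group. We conclude that
\emph{every K\"ahler monodromy acts trivially on $K^0(Z)_{tor}$ and on
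$K^1(Z)_{tor}$.}

\subsection{Removing the ambiguity}

The involution $\iota:k\mapsto-k$ preserves all our data and normalizes $S$.
It acts on the mirror for every $\psi$, so it commutes with the monodromies.
By part (b) of the theorem, it corresponds to the geometrical action of
$z_k\mapsto z_{-k}$ on $K^0(Z)$.

This action is trivial modulo torsion, because $H^{ev}(Z,\mathbb Q)$ is
generated by the hyperplane class. By \eqref{eq:AH}, the torsion subgroup is
$\operatorname{Hom}(\pi_1(Z),U(1))$. The involution inverts both generators
of $\pi_1(Z)$, so it acts on the torsion as $-1$. For any $v$, the class
$\iota v-v$ is torsion and has a unique half in $\BZ_5\times\BZ_5$, and
$v+\frac12(\iota v-v)$ is invariant. Hence
\begin{equation}
K^0(Z)=K^0(Z)^\iota\oplus K^0(Z)_{tor},
\end{equation}
and every monodromy preserves both summands.

The first two classes in \eqref{eq:basis} are visibly invariant. The other
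two lie in the subgroup with vanishing rank and first Chern class. That
subgroup is preserved by $\iota$ and is torsion-free, so these classes are
invariant too. Thus \eqref{eq:basis} is a basis of $K^0(Z)^\iota$.

It follows that \emph{each monodromy acts on \eqref{eq:basis} by its matrix
on $K^0/K^0_{tor}$, with no torsion correction.} Apply this to $v=\CO_C$ in
\eqref{eq:ambig}. We get $(5-l)\vartheta=0$, and so $\vartheta=0$.

\end{document}
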